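\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}\newcommand{\V}{\mathcal V}\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}\newcommand{\Su}{\mathcal S}\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}\newcommand{\CC}{\mathcal C}\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}\newcommand{\ZZ}{\mathcal Z}\newcommand{\M}{\mathcal M}
\newcommand{\lag}{\mathfrak l}\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Hom}{Hom}
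\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\CT}{CT}

\title{A class number formula for $K_1$ of products\\ of Drinfeld modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X_1,X_2$ be Drinfeld modular curves $X_0(I)$ of arbitrary level over
$\F_q(T)$, or elliptic curves with split multiplicative reduction at $\infty$.
We prove that the integral $h^1\otimes h^1$ part of
$H^3_\M(X_1\times X_2,\Z(2))$ is finitely generated, of the rank predicted by
Beilinson. Its regulator gives the leading term of the Rankin--Selberg zeta
function through a class number formula that is exact at every prime, including
the characteristic. For elliptic curves with coprime conductors this determines
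the index of the element constructed by Consani and Sreekantan.

\medskip
{\bf Math. Subj. Class. Num.}: 11G40, 11G09, 14C35, 19F27.
\end{abstract}

\section{Introduction}

For a real quadratic field with character $\chi$, class number $h$, fundamental
unit $\epsilon>1$ and circular unit $U_\chi$, one has
\begin{equation}\label{classical}
L'(0,\chi)=\log|U_\chi|,\qquad L'(0,\chi)=h\log\epsilon,\qquad
|U_\chi|=\epsilon^h .
\end{equation}
The first identity is a computation with one explicit unit. The second involves
the whole unit group and the class group, and the third compares the two.
Following Beilinson \cite{be}, Consani and Sreekantan \cite{cs} proved an
analogue of the first identity for $K_1$ of $X_0(I)\times X_0(I)$, with $I$
square-free. Here we prove analogues of the other two.

Let $A=\F_q[T]$ and $K=\F_q(T)$. Call a smooth projective curve over $K$
\emph{modular} if it has positive genus and a rational point, and its Jacobian is
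an isogeny factor of a power of some $J_0(I)$. Examples are the curves $X_0(I)$
of positive genus and the elliptic curves with split multiplicative reduction at
$\infty$ \cite{gr}. Let $X_1,X_2$ be modular, with genera $g_i$, Jacobians $J_i$
and minimal regular models $\Su_i\to\PP^1$. Let $\X$ be a projective resolution
of $\Su_1\times_{\PP^1}\Su_2$, chosen as in section~6. Rational points on the
$X_i$ define a projector $\eps$ on $\X$, with integer coefficients, which
generically cuts out $h^1(X_1)\otimes h^1(X_2)$. Put $M=(\X,\eps)$. The groups
that replace the units and the ideal classes are
\[
\E=\eps H^3_\M(\X_A,\Z(2)),\qquad \Cl=\eps CH^2(\X_A),
\]
where the subscript denotes restriction to $\operatorname{Spec}A$. The regulator
on $\E$ is the boundary map at $\infty$.

Put $t=q^{-1-s}$. Let $L_A(s)$ be the $L$-function of $H^1(X_1)\otimes H^1(X_2)$
in the variable $t$, without its factor at $\infty$. Let
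$Z_A(t)=\exp\sum\nu_nt^n/n$, where, counting points over $\F_{q^n}$,
\[
\nu_n=\#\X_A-(q^n+1)(\#\Su_{1,A}+\#\Su_{2,A})+q^n(q^n+1)^2 .
\]
The two functions have the same Euler factors at the primes of good reduction.
Write $Z_A^*$ for the leading coefficient of $Z_A$ in powers of $1-qt$.

\begin{thm}\label{main}
Let $X_1,X_2$ be modular curves over $K$.
\begin{itemize}
\item[(a)] The groups $\E$ and $\Cl$ are finitely generated. The groups $\Br(M)$
and $H^3_\nr(M)=\eps H^3_\nr(\X,\Q/\Z(2))$ are finite. The regulator has finite
kernel on $\E$, and
\[
\rk\E=g_1g_2-\rk\Hom(J_1,J_2)=\ord_{s=0}L_A(s).
\]
\item[(b)] Let $R$ be the covolume of the regulator and $w=|\E_\tors|$. Then
\begin{equation}\label{cnf}
Z_A^*=\pm\,q^{\chi}\,(1-q^{-1})^{g_1g_2}\,\frac{hR}{w},\qquad
h=\frac{|\Cl_\tors|\cdot|H^3_\nr(M)|}{d_A\cdot|\Br(M)|}.
\end{equation}
Here $\chi=\chi(\OO_\X)-\chi(\OO_{\Su_1})-\chi(\OO_{\Su_2})+1$, and $d_A$ is the
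discriminant of the pairing between $\Cl$ and the components of the finite
fibres.
\end{itemize}
\end{thm}

The numbers $R$ and $d_A$ are defined in section~7.2. The curves may be equal,
and there is no condition on the level or on $q$. The analogue of the third
identity in \eqref{classical} is as follows.

\begin{thm}\label{index}
Let $X_1,X_2$ be elliptic curves with split multiplicative reduction at $\infty$
and conductors $I_1\infty$, $I_2\infty$, where $(I_1,I_2)=1$. Then $\Cl$ is
finite, $d_A=1$, and $\E/\E_\tors$ is infinite cyclic. If $\xi$ is a generator,
the element $\Xi\in\E\otimes\Q$ attached to the modular unit $\Delta_{I_1I_2}$ is
\[
\Xi=\pm\,(q-1)(q^2-1)\,\frac{c_1c_2}{q^{a_1+a_2-2}}\cdot\frac{h}{c\,w}\;\xi .
\]
Here $12a_i$ is the degree of the minimal discriminant of $X_i$, $c_i$ is the
Manin constant of the modular parametrization (section~7.3), and $c$ is an
explicit product of local terms (section~8.1).
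\end{thm}

The closest earlier result is due to Sreekantan \cite{sr}. He identified the
regulator of \cite{cs} with a boundary map and computed it for eigenforms of
square-free level. He also conjectured that the boundary maps determine the
motivic cohomology up to finite groups, whose orders give the special value. For
$K_2$ of a single curve see P\'al \cite{pal}. These papers construct elements,
and so bound the groups from below.

Our upper bound comes from a relation between Frobenius and Hecke correspondences
on zero-cycles of $\X$. Relations of this Stickelberger type were found by
Anderson \cite{an} in rank one, using a theta divisor, and by \'Alvarez \cite{al}
for the standard $L$-function of one Drinfeld modular variety. We reach the
convolution by combining Anderson's idea with the doubling method \cite{pr} for
$SO(4)$. The passage from such a relation to finiteness theorems and special
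values follows Soul\'e \cite{so}, Bloch--Srinivas \cite{bs}, Milne \cite{mi} and
Kahn \cite{ka1}. The method needs a base of genus zero and trivial central
characters. We do not know whether $H^3_\nr(M)$ vanishes.

Section~3 attaches an orthogonal bundle of rank eight to two pairs of Drinfeld
modules. Section~4 intersects three theta divisors of such bundles, and section~5
deduces the relation. Section~6 proves finite generation and computes a special
value for $M$. Section~7 treats the regulator, and section~8 completes the proofs.

\section{Notation}

\begin{itemize}
\item[-] $p$ is the characteristic. A place $v$ of $K$ has completion $K_v$,
integers $\OO_v$, uniformizer $\varpi_v$ and residue field of order $q_v$. We put
$t_v=t^{\deg v}$.
\item[-] $\kk$ is an algebraically closed field of infinite transcendence degree
over $\F_q$. The map $\sigma$ raises coefficients to the $q$-th power and fixes
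$T$. $\Fr$ is the Frobenius morphism of an $\F_q$-variety. A $\kk$-point is
\emph{generic} if it lies over a generic point.
\item[-] $[n]=(q^n-1)/(q-1)$.
\item[-] $G^\vee=\Hom(G,\Z)$, and $z(u)=|\ker u|/|\operatorname{coker}u|$ for a
homomorphism $u$.
\item[-] A \emph{Lagrangian} is a half-dimensional subspace on which a quadratic
form vanishes. An isometry is \emph{proper} if it respects the two families of
Lagrangians. Two lattices or bundles are \emph{neighbours} if their intersection
has colength one in each.
\end{itemize}
We use Drinfeld's decomposition of $H^1(X_0(I))$ into the representations $V_f$
attached to newforms of level dividing $I$, and the split toric reduction of
$J_0(I)$ at $\infty$ \cite{dr1,gr}. We also use that cusp forms are tempered at
every place \cite{dr2} and that cuspidal divisors of degree zero are torsion
\cite{ge2}.

\section{Preliminaries on orthogonal bundles}

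\subsection{The bundle of a pair of Drinfeld modules}

A point $z=(\theta,\alpha_1,\alpha_2)\in\mathbb A^3(\kk)$ gives two Drinfeld
modules $\varphi_{i,T}=\theta+\alpha_i\tau+\tau^2$. The motive $M_i=\kk\{\tau\}$
of $\varphi_i$ has the $\kk[T]$-basis $1,\tau$, in which $\tau$ acts by
$\Phi_i\sigma$ with
$\Phi_i=\left(\begin{smallmatrix}0&T-\theta\\1&-\alpha_i\end{smallmatrix}\right)$.
Put
\[
N_z=\Hom_{\kk[T]}(M_1,M_2)\otimes\kk(T)=\mathrm{Mat}_2(\kk(T)),\qquad
\tau w=\Phi_2w^\sigma\Phi_1^{-1}.
\]
This is a quadratic space for $\det$, with bilinear form $\langle\,,\rangle$, and
$\tau$ is a proper $\sigma$-linear isometry. Let $W_z\subset N_z$ be the bundle
on $\PP^1_\kk$ of matrices that are everywhere integral and are upper triangular
modulo $\varpi_\infty$. Then $W_z\cong\OO^3\oplus\OO(-1)$. Put $W^a_z=\tau^aW_z$.
The $\Phi_i$ normalize the Iwahori order at $\infty$ and differ by a unit of it.
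At $\theta$ they have elementary divisors $1,T-\theta$. Hence $W_z^a$ and
$W_z^{a+1}$ are neighbours which differ only at $\theta^{q^a}$. For $a\ge0$ these
definitions make sense in families.

At a place $v$ away from $\theta$, Lang's theorem shows that the completion of
$W_z$ is generated by its $\tau$-invariants. These form an $\OO_v$-lattice
$T_v(z)$, and all $\tau$-stable subspaces and lattices descend to
$T_v(z)\otimes K_v$. For finite $v$ we have $T_v(z)=\Hom(T_vM_1,T_vM_2)$, where
$T_vM_i$ is dual to the Tate module of $\varphi_i$.

\begin{lem}\label{simple}
(i) $T_\infty(z)$ is anisotropic. Hence $N_z$ has no non-zero $\tau$-stable
totally isotropic subspace.

(ii) If $z$ is generic, the only $\tau$-stable $\kk(T)$-subspaces of $N_z$ are
$0$ and $N_z$. Hence $w,\tau w,\tau^2w,\tau^3w$ is a basis for every $w\ne0$, and
no non-zero finite-dimensional $\kk$-subspace is $\tau$-stable.
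\end{lem}
\begin{proof}
(i) The kernel of an invariant matrix of rank one would be a $\tau$-stable line
in the completion $\kk((\tau^{-1}))$ of $M_1$. But the degree in $\tau$ is
constant modulo $2$ on a line.

(ii) A stable subspace is defined over a finitely generated field. So it gives a
subspace of $T_v(z)\otimes K_v$, for finite $v$, which is stable under an open
subgroup of the monodromy group. A generic Drinfeld module has geometric
monodromy $SL_2(\OO_v)$ \cite{dr1}, and $\alpha_1,\alpha_2$ are independent. Open
subgroups of $SL_2(\OO_v)^2$ act irreducibly on $\mathrm{Mat}_2(K_v)$, which
proves the first claim. A stable finite-dimensional $\kk$-space is spanned by
invariant vectors, and each of these would span a stable line.
\end{proof}

\subsection{Doubling}

Fix a finite set $S$ of places containing $\infty$, and let $U=\PP^1-S$. Put
$\Lambda_v=\mathrm{Mat}_2(\OO_v)$ for finite $v$, and let $\Lambda_\infty$ be one
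of the lattices $T_\infty(z)$. A \emph{framing} of $z\in U\times\mathbb A^2$
consists of bases of the $T_vM_i$ for finite $v\in S$ and a proper isometry
$T_\infty(z)\cong\Lambda_\infty$. It identifies $T_v(z)$ with $\Lambda_v$ by a
similitude whose multiplier is a unit. Framings form a torsor under a compact
group. Dividing by a small open normal subgroup gives a finite \'etale cover
$Y\to U\times\mathbb A^2$.

Write $Q(w,w')=\det w-\det w'$. A \emph{gluing datum} is a family of lattices
$\LL_v\subset(\Lambda_v\otimes K_v)^2$, $v\in S$, self-dual for
$\varpi_v^{-n_v}Q$, with $\sum n_v\deg v=2$. Choose a differential $\eta$ on
$\PP^1_{\F_q}$ with divisor $-\sum n_vv$. We take the level of $Y$ deep in terms
of $\LL$. We consider only pairs $y,y'\in Y$ whose multipliers agree at that
level, which is an open and closed condition. Primes denote objects attached to
$y'$. Define
\[
\V^{a,b}\subset N\oplus N'
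\]
to be $W^a\oplus W'^{\,b}$ over $U$ and the lattice generated by $\LL_v$ at
$v\in S$. The form $Q\eta$ makes $\V^{a,b}$ self-dual with values in the
canonical bundle $\omega$, so $\chi(\V^{a,b})=0$. Also
$\tau\V^{a,b}=\V^{a+1,b+1}$. Put $H^{a,b}=H^0(\V^{a,b})$ and
$h_{a-b}=\dim H^{a,b}$. Since $H^0(\omega)=0$, \emph{the space $H^{a,b}$ is
totally isotropic}.

We recall two facts from Mumford \cite{mu1}; with quadratic forms the proofs hold
in every characteristic. First, $h^0(\V)$ is locally constant modulo $2$ in a
family of such self-dual bundles, because $H^0(\V)$ is the intersection of two
Lagrangians in $\V(D)/\V(-D)$ for a large divisor $D$. Second, if $\V,\V'$ are
neighbours, one of $H^0(\V),H^0(\V')$ is a hyperplane in the other. Indeed, by
Riemann--Roch and the residue theorem, $H^0(\V+\V')$ maps onto an isotropic line
in the hyperbolic plane $(\V+\V')/(\V\cap\V')$.

\subsection{Sections and isogenies}

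From now on $y$ is generic. An \emph{equivalence} is an isometry
$\gamma:N\to N'$ that commutes with $\tau$. Part (ii) below is the argument
familiar from characteristic subspaces \cite{og}.

\begin{lem}\label{sections}
(i) A non-zero $\tau$-stable totally isotropic subspace of $N\oplus N'$ is the
graph of an equivalence.

(ii) If $H^{a,b}\ne0$, it is not $\tau$-stable, and it has a basis
$s,\tau s,\dots,\tau^{h-1}s$, where $h=h_{a-b}$.

(iii) If $h_a>0$, then $h_{a-1}$ and $h_{a+1}$ are not both larger than $h_a$.

(iv) If $h_0\ge4$, then $H^{0,0}$ spans the graph of an equivalence.
\end{lem}
\begin{proof}
(i) By Lemma~\ref{simple} the subspace meets $N$ and $N'$ trivially and projects
onto $N$.

(ii) By (i) there is no invariant isotropic vector, so $H=H^{a,b}$ has no
non-zero stable subspace. Comparing $H$ and $\tau H$ with $H^{a+1,b}$ shows that
$H\cap\tau H$ is a hyperplane in $H$. Hence
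$H\cap\tau^{-1}H\cap\dots\cap\tau^{1-h}H$ contains some $s\neq0$. Its translates
are independent, since a relation would give a stable subspace.

(iii) Otherwise $H^{a+1,0}$ and $H^{a,1}$ both equal $H+\tau H$, where
$H=H^{a,0}$. This is impossible, because
$\V^{a+1,0}\cap\V^{a,1}\subset\V^{a,0}$.

(iv) By (i), the vectors $s,\dots,\tau^3s$ are independent over $\kk(T)$, so they
span a Lagrangian. It meets its image under $\tau$ in dimension at least $3$.
The two lie in the same family, so they are equal.
\end{proof}

Given an equivalence $\gamma$, put $L^{a,b}=\{w:(w,\gamma w)\in\V^{a,b}\}$, a
bundle of rank four. The adjugate is an improper equivalence $\iota$ between the
spaces attached to $(\varphi_1,\varphi_2)$ and $(\varphi_2,\varphi_1)$. The
vanishing of $H^1$ below is a form of Drinfeld's lemma \cite{mu2}.

\begin{lem}\label{isog}
Let $\gamma$ be an equivalence.

(i) We have $\theta'=\theta^{q^k}$ for a unique $k\in\Z$, and $\gamma W^k=W'$ at
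all points transcendental over $\F_q$. If $\gamma$ is proper, then
$\gamma w=u_2wu_1^{-1}$ with $\tau$-equivariant $u_i$ and $\det u_1=\det u_2$.
The pair $(u_1,u_2)$ is unique up to $K^*$, and $u_i$ gives a quasi-isogeny
between $\Fr^k\varphi_i$ and $\varphi_i'$.

(ii) Let $q^{e_v(\gamma)}$ be the volume of $\{w:(w,\gamma w)\in\LL_v\}$ relative
to $T_v(z)$, where $\LL_v=T_v(z)\oplus T_v(z')$ for $v\notin S$. Then
\[
\chi(L^{a,b})=e(\gamma)-|a-b-k|,\qquad e(\gamma)=3+\sum\nolimits_ve_v(\gamma).
\]

(iii) If $H^0(L^{a,b})\ne0$, then $H^1(L^{a,b})=0$ and $H^{a,b}=H^0(L^{a,b})$.
\end{lem}
\begin{proof}
(i) Using $\iota$, assume that $\gamma$ is proper. Then $\gamma w=u_2wu_1^{-1}$
with $\det u_1=\det u_2=\delta$, and $\Phi_i'u_i^\sigma=\lambda u_i\Phi_i$ for a
single $\lambda\in\kk(T)^*$. Thus
$(T-\theta')\delta^\sigma=\lambda^2(T-\theta)\delta$. Sum the orders of both
sides over each $\sigma$-orbit in $\kk$. By parity, $\theta'$ lies in the orbit
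of $\theta$, and then $\lambda$ has total order zero on every orbit. So
$\lambda=f^\sigma/f$ for some $f$, and dividing the $u_i$ by $f$ makes
$\lambda=1$.

The lattices $u_i\tau^kM_i$ and $M_i'$ both agree with their images under $\tau$
away from $\theta'$. If they differed at a transcendental point, they would
differ along its whole forward or backward orbit, which is infinite. So they
differ only at algebraic points, where both are $\tau$-stable.

(ii) This follows from (i) and $\chi(W)=3$.

(iii) Write $L=L^{a,b}$, and let $L^\sharp\subset N$ be its dual for
$\langle\,,\rangle\eta$. We have $\chi(L+\tau L)=\chi(L)+1$ and
$h^0(L+\tau L)>h^0(L)$, so $h^1(L+\tau L)\ge h^1(L)$. By Serre duality
$H^0(L^\sharp)\cap\tau H^0(L^\sharp)=H^0(L^\sharp)$. This space is therefore
stable, and it vanishes by Lemma~\ref{simple}. Finally take $s$ as in
Lemma~\ref{sections}(ii). Its image in $(N\oplus N')/\mathrm{graph}(\gamma)\cong N$
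is killed by a non-zero polynomial in $\tau$, so it is zero.
\end{proof}

\section{Theta functions and their common zeros}

For large $n$, the bundle $\V^{a,b}$ is the kernel of a map from
$(W^a\oplus W'^{\,b})(nS)$ onto a torsion sheaf that the framings trivialize.
Hence $R\Gamma(\V^{a,b})$ is represented by a square matrix of regular functions
of $y'\in Y_\kk$ when $b\ge0$, and of $(y,y')$ when $a,b\ge0$. Call its
determinant $\vartheta^{a,b}$. Up to a unit,
$\vartheta^{0,2}=(\vartheta^{-2,0})^{q^2}$.

\begin{prop}\label{mult}
On the components of $Y_\kk$ where $h_0$ is even, the functions
$\vartheta^{0,2},\vartheta^{0,0},\vartheta^{2,0}$ have finitely many common
zeros. These are the points $y'$ admitting an equivalence $\gamma$ with
$e(\gamma)-|k|=2m$ for an integer $m\ge2$. Such a $\gamma$ is unique, and the
intersection multiplicity at $y'$ is
\[
8q^2\cdot q^{3\max(0,-k)}\,[m-1][m][m+1].
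\]
\end{prop}

By Lemma~\ref{sections}(iii), the even numbers $h_{-2},h_0,h_2$ are all positive
exactly when $h_0\ge4$. Lemmas \ref{sections}(iv) and \ref{isog} then give the
description of the zeros. All of them are algebraic over $\F_q(y)$, so they are
finite in number.

For the multiplicity we may assume $k\ge0$. Indeed, the three functions on
$Y\times Y$ are permuted by exchanging the factors and transposing $\LL$. The
multiplicity at $y'$ is the length of their zero scheme at the point under
$(y,y')$, times the inseparable degree of $\F_q(y,y')/\F_q(y)$. Isogenies in
generic characteristic are separable, so this degree is $q^{3\max(0,-k)}$.

\subsection{Deformation along an arc}

Identify $N'$ with $N$ by $\gamma$. Put $L=L^{0,0}$ and write
$H^0(L)=\langle s_0,\dots,s_{2m-1}\rangle$ with $s_j=\tau^js_0$. For $l\ge0$ let
$\theta_l=\theta'^{\,q^l}$, and let $P_l^-,P_l^+$ be the stalks of
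$W'^{\,l},W'^{\,l+1}$ at $\theta_l$. As $k\ge0$, the bundles $W^{-2},W,W'$ all
have stalk $P_l^-$ there.

Let $\mu_0$ be a linear form on $P_0^-$ with kernel $P_0^-\cap P_0^+$, and put
$\mu_l=\sigma^l\mu_0\tau^{-l}$. Then $\mu_l(s_j)=0$ for $j>l$. Moreover
$\mu_0(s_0)\ne0$, because $h^0(L^{0,1})=2m-1$. Hence $\mu_l(s_l)\neq0$.

Consider an arc $\operatorname{Spec}\kk[[t]]\to Y_\kk$ through $y'$, of order
$\nu$ and with leading tangent vector $\xi\ne0$. Work over $R=\kk[t]/t^n$ with
$n$ large. For $q^j\ge n$ the map $\sigma^j$ factors through $\kk$, so $\tau^j$
identifies the deformation of $N'$ with $N\otimes R$. This respects $\tau$, the
form and the framings, and makes $W'^{\,j}$ constant. Therefore the deformation
of $W'$ only replaces each $P_l^-$ by a neighbour $P^-_{l,R}=\tau^lP^-_{0,R}$ of
$P_l^+\otimes R$.

Let $x_0:P_0^+\otimes R\to R$ be a surjection whose kernel is the intersection
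with $P^-_{0,R}$, and choose $p_+$ with $x_0(p_+)=1$. Choose $p_-\in P_0^-$ with
$\mu_0(p_-)=1$. Define an $R$-linear isomorphism
$1+U_0:P_0^-\otimes R\to P^-_{0,R}$ by $w\mapsto w-x_0(w)p_+$ on $\ker\mu_0$ and
by lifting $p_-$. Then $U_0$ is $t^\nu$ times a sum of two tensors of rank one.
Its translate $U_l$ has the same shape, with $t^{\nu q^l}$.

Let $b(w,w')$ be the coefficient of $t^\nu$ in
$\Res_{\theta_0}\langle U_0w,w'\rangle\eta$. Since $\det$ is integral on
$P^-_{0,R}$, we have $b(fw,w)=0$ for every regular function $f$. Also $b$
vanishes on $\ker\mu_0\times\ker\mu_0$. It follows that $b=\mu_0\wedge\lambda_0$
for a linear form $\lambda_0$ on the fibre $P_0^-/(T-\theta_0)P_0^-$. On
$\ker\mu_0$ it is linear in $\xi$, and it is a non-zero multiple of the
coefficient of $t^\nu$ in $x_0$. Put $\lambda_l=\sigma^l\lambda_0\tau^{-l}$.

We have $b\ne0$. Otherwise $\Hom(M_1',M_2')$ would be constant to first order, so
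both lattices $M_i'$ would move by one scalar $1+t^\nu f$. They contain the
constant lattices $\tau M_i'$, which have primitive vectors, so $f$ has no pole.
Then both Drinfeld modules are constant to first order, and $\xi=0$.

\begin{lem}\label{matrix}
For $a=0,-2$, the complex $R\Gamma(\V^{a,0})$ over $R$ is represented by a
bilinear form $\sum_{l\ge0}t^{\nu q^l}B_l$ on $H^{a,0}\otimes R$. Each $B_l$ is a
sum of two tensors of rank one, and $B_l\equiv\pm\mu_l\wedge\lambda_l$ modulo $t$.
\end{lem}
\begin{proof}
Use the \v Cech complex for the formal discs at the $\theta_l$ and their
complement. Its differential is the constant one plus $U=\sum U_l$. Choose a
contraction of the constant complex onto its cohomology, with inclusion $i$,
projection $r$ and homotopy $\kappa$. The deformed complex is equivalent to
$B(U)=rU(1+\kappa U)^{-1}i$, and
\[
B(U+U')-B(U)=r(1+U\kappa)^{-1}\,U'\,(1+\kappa(U+U'))^{-1}i .
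\]
Add the $U_l$ one at a time, and identify $H^1$ with the dual of $H^0$ by
residues.
\end{proof}

Put $G_j(\xi)=\det(\lambda_l(s_i))_{0\le l<j\le i<2j}$, a form of degree $[j]$
in $\xi$. In the expansion of a $2j\times2j$ minor, the term of lowest order uses
both tensors of each of $B_0,\dots,B_{j-1}$. Hence
\begin{equation}\label{lead}
\textstyle\bigwedge^{2j}\bigl(\sum t^{\nu q^l}B_l\bigr)=
\pm\,t^{2\nu[j]}\bigl(\bigwedge_{l<j}\mu_l\wedge\lambda_l\bigr)^{\otimes2}
+\text{higher terms}.
\end{equation}
So, up to non-zero constants, the Taylor series of $\vartheta^{0,0}$ and
$\vartheta^{-2,0}$ at $y'$ begin with $G_m^2$ and $G_{m-1}^2$.

\subsection{Transversality}

\begin{lem}\label{trans}
For every $\xi\ne0$, the forms $\mu_l,\lambda_l$ with $0\le l\le m-2$ are
independent on $H^0(L)$. Their common kernel is therefore a plane
$\K\subset\langle s_{m-1},\dots,s_{2m-1}\rangle$.
\end{lem}
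\begin{proof}
Suppose that $\sum(c_l\lambda_l+d_l\mu_l)=0$ is a non-trivial relation. Some
$c_l$ is non-zero; let $l_0\le l_1$ be the extreme such indices. By Serre duality
there is a rational section $w\ne0$ of $L^\sharp$ whose only poles are simple
ones at the $\theta_l$, with residues $c_l\lambda_l+d_l\mu_l$.

Choose $u\neq0$ in $\langle s_{m-1},\dots,s_{m-1+l_1-l_0}\rangle$ killed by
$\lambda_l$ for $l_0\le l<l_1$. The differential $\langle w,u\rangle\eta$ has at
most one simple pole. So it is zero, and $\lambda_{l_1}(u)=0$. Then $\tau u$ is
killed by $\lambda_l$ for $l_0<l\le l_1$. In the same way
$\langle w,\tau u\rangle=0$ and $\lambda_{l_0}(\tau u)=0$. This continues while
$\tau^iu\in H^0(L)$, that is, for $i\le m-(l_1-l_0)$.

So $w$ is orthogonal to $u,\tau u,\tau^2u$, and also to $\tau^3u$ unless
$(l_0,l_1)=(0,m-2)$. In that case $\langle w,\tau^{-1}u\rangle\eta$ has at most a
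simple pole at $\theta_{m-2}$, and vanishes. In both cases $w$ is orthogonal to a
basis of $N$, by Lemma~\ref{simple}. This is a contradiction.
\end{proof}

\begin{lem}\label{coprime}
$G_{m-1}$ and $G_m$ have finitely many common zeros in $\PP^2$.
\end{lem}
\begin{proof}
We have $\lambda_l(s_j)=\beta_{j-l}^{q^l}$ with $\beta_d=\lambda_0(s_d)$ for
$0<d<2m$. For this proof only, set $\beta_d=0$ for $d\ge2m$, and use the same
formula to define $\lambda_l(s_j)$ for all $j>l$, and so $G_{m+1}$. It suffices
to show that $G_{m-1},G_m,G_{m+1}$ have no common zero.

At such a zero, $G_m=0$ gives $\K\cap\tau\K\ne0$, so
$\K=\langle u,\tau u\rangle$. Next, $G_{m-1}=0$ gives a non-zero element of $\K$
involving only $s_j$ with $j\le2m-3$, so $u$ has this property. Finally,
$G_{m+1}=0$ says that $\lambda_0,\lambda_1$ are dependent on $\tau^2\K$. Since
$\lambda_1(\tau^2u)=0$ and $\lambda_1(\tau^3u)=\lambda_0(\tau^2u)^q$, we get
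$\lambda_0(\tau^2u)=0$. Hence $\tau^2u\in\K$, and $\K$ is stable, which is
impossible.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{mult}]
By Lemma~\ref{coprime}, the equations $\vartheta^{-2,0}=\vartheta^{0,0}=0$ define
a curve of multiplicity $4[m-1][m]$ at $y'$. It remains to show that
$\vartheta^{2,0}$ has order $2\nu[m+1]$ on each branch of order $\nu$. We work
over the ring $\kk[[t]]$ of such a branch.

At its generic point $h_0=2$ and $h_{-2}\ge2$, so $h_{-1}=3$ by
Lemma~\ref{sections}(iii). Thus $H^{1,1}\subset H^{0,1}$. By \eqref{lead} and
Lemma~\ref{trans}, the torsion of $H^1(\V^{0,0})$ has length $2\nu[m-1]$, and
$H^0(\V^{0,0})$ reduces to $\K$. Let $u_1$ generate
$H^0(\V^{0,0}\cap\V^{1,1})$, and put $u_j=\tau^{j-1}u_1$. Denoting reduction by
a bar, we get $\K=\langle\tau^{-1}\bar u_1,\bar u_1\rangle$. So $u_2,u_3$ is a
basis of $H^0(\V^{2,2})$, and the torsion of $H^1(\V^{2,2})$ has length
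$2\nu q^2[m-1]$.

The bundle $\V^{2,2}\cap\V^{2,0}$ is cut out in $\V^{2,2}$ by $x_0$ and its
translate $x_1$. Let $x$ be the matrix of these two forms on $u_2,u_3$. As
$x_1(u_2)=0$ and $x_1(u_3)=x_0(u_2)^q$, we have $\det x=x_0(u_2)^{1+q}$.

We claim that $x_0(u_2)$ has order $\nu$. Modulo $t^\nu$ the section $u_1$ lies
in the diagonal of $N\oplus N$. So $u_2\equiv(w,w)$ modulo $t^{q\nu}$, and
$w\in P_0^-\cap P_0^+$ because $u_2\in H^{0,1}$. The coefficient of $t^\nu$ in
$x_0(u_2)$ is thus a non-zero multiple of $\lambda_0(\bar u_2)$. Now $\bar u_2$
lies in $\tau\K$ and in $H^0(L^{0,1})\subset H^0(L)$. If $\lambda_0(\bar u_2)=0$,
then $\bar u_2\in\K$ and $\K$ is stable. This proves the claim.

Passing from $\V^{2,2}$ to $\V^{2,2}\cap\V^{2,0}$ adds $\operatorname{coker}x$ to
the torsion of $H^1$. Passing on to $\V^{2,0}$ divides $H^1$ by a free module of
rank two, which by self-duality maps to the free quotient of $H^1$ by the
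transpose of $x$. Therefore
\[
\ord\vartheta^{2,0}=2\nu q^2[m-1]+2\nu(1+q)=2\nu[m+1].\qedhere
\]
\end{proof}

\section{Frobenius and the Rankin--Selberg convolution}

Let $X_1,X_2$ be modular, with rational points $o_i$. Take $S$ large, so that the
curves and the correspondences relating them to $X_0(I)$ spread out over $U$.
Let $\X_U$ be the product of the smooth models. For $z=(z_1,z_2)\in\X_U(\kk)$ put
$\{z\}=([z_1]-[o_1])\times([z_2]-[o_2])$.

\begin{thm}\label{stick}
There is $\Pi\in\Z[t]$ with $\Pi(q^2)\ne0$ such that $\Pi(\Fr)\{z\}=0$ in
$CH_0(\X_{U,\kk})\otimes\Q$ for all generic $z$.
\end{thm}

The generic $\{z\}$ above a transcendental $\theta$ span the image of
$J_{1,\theta}(\kk)\otimes J_{2,\theta}(\kk)$. So we may assume that
$X_1=X_2=X_0(I)$, that $o_i$ is a cusp, and that $S$ contains the primes dividing
$I$. Let $\mathcal G\subset CH_0(\X_{U,\kk})\otimes\C$ be the span of the generic
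$\{z\}$. The operator $\Fr$ acts invertibly on $\mathcal G$, and so does the
exchange of factors, again written $\iota$. Pairs of Hecke correspondences of
level $I$, including those at primes of $S$, act through
$\operatorname{End}(J_0(I))^{\otimes2}$. They generate a finite-dimensional
algebra $\mathcal H$ commuting with $\Fr$. The operators away from $S$ give a
decomposition $\mathcal G=\bigoplus\mathcal G_{f,g}$ indexed by pairs of newforms.

\subsection{The relation}

The zero-cycle of Proposition~\ref{mult} is a complete intersection in an affine
variety, so it is rationally trivial. Push it forward along the finite map from
$Y$ to the product of the affine modular curves. Then apply $z'\mapsto\{z'\}$,
which respects rational equivalence because the cusps are torsion. Finally,
average over the points $y$ above a generic $z$.

By Lemma~\ref{isog}(i), a pair $(z',\gamma)$ with $\gamma$ proper is given by
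$k\in\Z$ and, at each finite $v$, by two lattices in the spaces
$T_vM_i\otimes K_v$. These lattices carry $\Gamma_0(I)$-structures, have equal
determinants, and are taken up to a common scalar. In addition one chooses monic
equations for the $\varphi_i'$, and the number of these choices is constant. The
improper pairs are obtained by composing with $\iota$.

Let $\ZZ_v(t)$ be the sum over the local data at a finite $v$, weighted by the
average of $t^{-e_v(\gamma)}$ over framings with equal multipliers. This weight
is invariant under both level subgroups, so $\ZZ_v(t)\in\mathcal H((t))$. Let
$\ZZ_\infty(t)$ be the average of $t^{-e_\infty(\gamma)}$ over the compact group
of proper isometries. It is a non-zero Laurent polynomial with non-negative
coefficients. Put
\[
\ZZ^+(t)=t^{-3}\sum_{m\ge2}[m-1][m][m+1]\,t^{2m}\cdot\prod_v\ZZ_v(t),
\]
and define $\ZZ^-(t)$ in the same way from the improper equivalences. Write $\CT$
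for the constant term of a Laurent series. Proposition~\ref{mult} gives the
following identity on $\mathcal G$:
\begin{equation}\label{rel}
\CT\bigl[\Psi(t)\,(\ZZ^+(t)+\ZZ^-(t)\iota)\bigr]=0,\qquad
\Psi(t)=\sum_{k\in\Z}q^{3\max(0,-k)}\,t^{|k|}\Fr^k .
\end{equation}
By linearity it remains true when each $\LL_v$ is a formal linear combination of
lattices with the same $n_v$. With $x=t^{-1}+q^3t$, summing the geometric series
gives
\begin{equation}\label{kernel}
(x-\Fr-q^3\Fr^{-1})\,\Psi(t)=t^{-1}-q^3t .
\end{equation}

\subsection{Local factors}

Let $v\notin S$. Scale $(u_1,u_2)$ to be integral and not both divisible by
$\varpi_v$. Elementary divisors show that
$e_v(\gamma)=-\deg v\cdot\ord_v\det u_1$. Hence, on $\mathcal G_{f,g}$,
\begin{equation}\label{euler}
\ZZ_v(t)=(1-t_v^2)\sum_{n\ge0}T_{v^n}\otimes T_{v^n}\,t_v^n
=(1-t_v^2)(1-q_v^2t_v^2)\,L_v(V_f\otimes V_g,t).
\end{equation}

\begin{lem}\label{bad}
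For finite $v\in S$, the series $\ZZ_v(t)$ converges for $0<|t|<q^{-1}$. There is
a combination of lattices for which $\ZZ_v(q^{-2})=1$.
\end{lem}
\begin{proof}
The formula for $e_v$ above holds up to a bounded error. By temperedness, the
pairs with $\ord_v\det u_1=n$ then contribute $O(n^2q_v^n|t_v|^n)$. This gives
the convergence.

Take $n\ge\ord_vI$ and
$\LL=\{(w,w')\in\Lambda_v^2:w\equiv w'\bmod\varpi_v^n\}$. The graph of a proper
isometry $\gamma$ reduces to a Lagrangian $\lag_\gamma$ in $\LL/\varpi_v\LL$, and
these all lie in one family. For $\lag$ in that family, its preimage
$\LL_\lag\subset\LL$ is self-dual for $\varpi_v^{-n-1}Q$. At $t=q^{-2}$,
replacing $\LL$ by $\LL_\lag$ multiplies $t^{-e_v(\gamma)}$ by
$q_v^{-8}|\lag\cap\lag_\gamma|^2$.

The matrix $(|\lag\cap\lag'|^2)$ is the Gram matrix of the characteristic
functions of the sets $\lag\times\lag$. These functions are independent. Indeed,
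a relation with coefficients $c_\lag$ gives $\sum_{\lag\supset\mathfrak p}c_\lag=0$
for every isotropic plane $\mathfrak p$. Fix a Lagrangian $\lag'$ in the other
family. The $\lag$ meeting $\lag'$ in a hyperplane form a projective $3$-space,
and planes $\mathfrak p\subset\lag'$ give its lines. A function on a finite
projective $3$-space whose sums over all lines vanish is zero.

So the matrix is invertible, and some combination of the $\LL_\lag$ has weight at
$t=q^{-2}$ supported exactly on $\{\lag_\gamma=\lag_1\}$. This is the group of
$\gamma\equiv1\bmod\varpi_v^{n+1}$. The weight is constant on it, and its
elements preserve the lattices and their level structures.
\end{proof}

We fix these combinations, and choose $\LL_\infty$ so that $\sum n_v\deg v=2$.

\begin{lem}\label{infty}
Changing the combination at $\infty$, one can multiply $(\ZZ^+,\ZZ^-)$ by
$(x,x)$, or by $(\phi(t),0)$, where $\phi$ is a Laurent polynomial with a simple
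zero at $q^{-2}$.
\end{lem}
\begin{proof}
The self-dual neighbours of $\LL$ correspond to the isotropic lines in
$\LL/\varpi_\infty\LL$. The $[4]$ lines in $\lag_\gamma$ raise $e_\infty(\gamma)$
by one, and the other $q^3[4]$ lower it by one. So summing over neighbours
multiplies both series by $b=[4]x$.

The number of Lagrangians meeting $\lag_\gamma$ in dimension $4,3,2,1,0$ is $1$,
$[4]$, $q(1+q^2)[3]$, $q^3[4]$, $q^6$ respectively. Apply
$\LL\mapsto\sum\LL_\lag$ twice, with $\lag$ in the family of the proper graphs,
and rescale by $\varpi_\infty^{-1}$. This multiplies $(\ZZ^+,\ZZ^-)$ by
$(a^2,b^2)$, where $a=t^{-2}+q(1+q^2)[3]+q^6t^2$. Since
$a-b=(x-q-q^2)(x-1-q^3)$, we can take $\phi=a^2-b^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stick}]
Work on $\mathcal G_{f,g}$. If $f\ne g$, the two terms of \eqref{rel} land in
$\mathcal G_{f,g}$ and $\mathcal G_{g,f}$, so they vanish separately; put
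$\ZZ=\ZZ^+$. If $f=g$, put $\ZZ=\phi\ZZ^+$. In both cases Lemma~\ref{infty} gives
$\CT[\Psi x^j\ZZ]=0$ for all $j\ge0$. By \eqref{kernel},
\[
\CT\bigl[(t^{-1}-q^3t)\,x^j\ZZ\bigr]=0\qquad(j\ge0).
\]
The polynomials $(t^{-1}-q^3t)x^j$ span the same space as the
$t^{-n}-q^{3n}t^n$. So the coefficients of $\ZZ=\sum z_nt^n$ satisfy
$z_n=q^{3n}z_{-n}$. In particular $\ZZ$ is a Laurent polynomial, and
\[
\ZZ(\Fr^{-1})=\CT[\Psi\ZZ]=0 .
\]
We evaluate $\ZZ(q^{-2})$ as a limit from below. By \cite{de}, the product
$\prod_{v\notin S}L_v(V_f\otimes V_g,t)$ converges for $|t|<q^{-2}$. At $q^{-2}$
it has a simple pole if $f=g$, and is finite and non-zero otherwise. Apart from
$\phi$, the remaining factors of $\ZZ$ tend to non-zero scalars, by \eqref{euler}
and Lemma~\ref{bad}. Hence $\ZZ(q^{-2})$ is a non-zero scalar.

Take the determinant of multiplication by $\ZZ(t)$ on the image of $\mathcal H$
in $\operatorname{End}(\mathcal G_{f,g})$. It is a scalar Laurent polynomial, it
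is a multiple of $\ZZ(t)$ by Cayley--Hamilton, and it is non-zero at $q^{-2}$. So
$\Fr$ is algebraic on $\mathcal G$ and $q^2$ is not an eigenvalue. Its minimal
polynomial has rational coefficients, which gives $\Pi$.
\end{proof}

\section{A special value of the zeta function}

\subsection{The motive}

The fibre of $\Su_i$ at $\infty$ is semistable with rational components. Let
$\Gamma_i$ be its dual graph. Frobenius acts trivially on $H_1(\Gamma_i)$ and
fixes the vertex of $o_i$. As no vertex has valency one, it acts trivially on
$\Gamma_i$. So over $\infty$ the singularities of $\Su_1\times_{\PP^1}\Su_2$ are
split ordinary double points. We blow these up. We then resolve the other
singularities projectively, leaving the regular locus unchanged \cite{cp}. This
defines $\X$.

The projections $p_i:\X\to\Su_i$ have sections $s_i$, given by the point $o_j$
with $j\neq i$. Let $\eta_j\in\Pic(\Su_j)$ be the class of the section $o_j$,
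corrected by a multiple of a fibre so that $o_j^*\eta_j=0$. Put
\[
\eps_i=1-p_i^*s_i^*-(p_j^*\eta_j)\cdot p_i^*p_{i*},\qquad\eps=\eps_1\eps_2 .
\]
The projection formula and base change show that the $\eps_i$ are commuting
projectors, and that
\begin{equation}\label{dec}
h(\X)\oplus h(\PP^1\times\PP^1\times\PP^1)\cong
M\oplus h(\Su_1\times\PP^1)\oplus h(\Su_2\times\PP^1)
\end{equation}
as integral Chow motives. The projector acts on all the cohomology theories below
(see \cite{gro} at $p$), compatibly with localization on $\PP^1$. It agrees with
its transpose $\eps^t$ over $U$. We write $H(M)=\eps H(\X)$, except that we use
$\eps^t$ for the two groups
\[
P=\Pic(\X)\big/\textstyle\sum p_i^*\Pic(\Su_i),\qquad
\Br(M)=\Br(\X)\big/\sum p_i^*\Br(\Su_i).
\]
Let $H^i_L$ denote \'etale motivic cohomology with coefficients $\Z(2)$. Then
$H^3_L=H^3_\M$, and there is an exact sequence \cite{ka2}
\begin{equation}\label{kahn}
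0\to CH^2(M)\to H^4_L(M)\to H^3_\nr(M)\to0 .
\end{equation}

\subsection{Finite generation}

\begin{prop}\label{fg}
$H^3_\M(M,\Z(2))$ and $H^3_\nr(M)$ are finite, and $CH^2(M)$ is finitely
generated.
\end{prop}
\begin{proof}
Over a finite extension of $K$ both curves have semistable models. Blowing up the
double points of their product gives a regular model whose fibre components are
geometrically birational to products of curves. Any other divisor lying over such
a fibre is ruled, by Abhyankar's theorem \cite[VI.1.2]{ko}. So every component of
a fibre of $\X$ is dominated by a product of curves. It follows that
$CH_0(\X_v\otimes\kk)\otimes\Q$ is killed by a polynomial in $\Fr$ whose roots
have absolute value at most $q$.

Multiplying $\Pi$ by these polynomials for $v\in S$, we find that
$\Pi(\Fr)\eps^t$ kills the generic point of $\X$, up to torsion. As in \cite{bs},
a multiple of this correspondence comes from $\Sigma\times\X$, where $\Sigma$ is
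a smooth projective surface mapping to $\X$. Now $\Fr^*$ acts as $q^2$ on motivic
cohomology of weight two \cite{gl} and on $H^3(\F_q(\X),\Q/\Z(2))$. Since
$\Pi(q^2)\ne0$, there is an integer $n>0$ that kills $H^3_\nr(M)$, and such that
multiplication by $n$ on $H^i_\M(M,\Z(2))$ factors through
$H^{i-2}_\M(\Sigma,\Z(1))$.

The last group is finite for $i=3$ and finitely generated for $i=4$. So the same
holds for $n^2H^i_L(M)$. The $n^2$-torsion of $H^i_L(M)$ is a quotient of the
finite group $H^{i-1}(M,\Z/n^2(2))$, where logarithmic de Rham--Witt sheaves are
used at $p$ \cite{mi}. The result follows from \eqref{kahn}.
\end{proof}

\subsection{The special value}

Let $Z(M,t)$ be the zeta function given by \eqref{dec}, and let $Z^*(M,r)$ be its
leading coefficient in powers of $1-q^rt$. We use the following form of Milne's
theorem \cite{mi}. Suppose that $q^2$ is not a multiple root of the minimal
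polynomial of Frobenius on any $\ell$-adic cohomology group of $M$ (crystalline
if $\ell=p$). Cup product with the generator of $H^1(\F_q,\Z_\ell)$ makes
$H^\bullet(M,\Z_\ell(2))$ a complex with finite cohomology groups. If $\chi_\ell$
is the alternating product of their orders, then up to an $\ell$-adic unit
\begin{equation}\label{milne}
Z^*(M,2)=\chi_\ell\cdot q^{2\chi(M,\OO)-\chi(M,\Omega^1)} .
\end{equation}
For $\ell\ne p$ Milne's proof applies unchanged to a direct summand. For $\ell=p$
this is \cite[Theorem~0.1]{mr}, applied to the summand of
$R\Gamma(\X,W\Omega^\bullet)$.

\begin{thm}\label{global}
The group $P$ is free, $\Br(M)$ is finite, and the intersection pairing between
$CH^2(M)\otimes\Q$ and $P\otimes\Q$ is perfect. Moreover
\[
Z^*(M,1)=\pm\,q^\chi\,
\frac{z(CH^2(M)\to P^\vee)\cdot|H^3_\nr(M)|}{|H^3_\M(M,\Z(2))|\cdot|\Br(M)|}.
\]
\end{thm}
\begin{proof}
Put $V=H^1(X_1)\otimes H^1(X_2)$, and let a bar denote base change to
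$\overline\F_q$. We have $\eps H^i(\bar\X_U,\Q_\ell)=H^{i-2}(\bar U,V)$.
Restriction from $\bar\X$ to $\bar\X_U$ is injective for $i\le1$, and for $i=2$
its kernel is spanned by divisors. The eigenvalues of Frobenius on
$H^0(\bar U,V(1))$ have weight zero and occur among the eigenvalues $1,q^{\pm1}$
at $\infty$, so they equal $1$. By the theorem of Zarhin and Mori \cite{mb}, this
space is $\Hom(J_1,J_2)\otimes\Q_\ell$.

The same holds for $\eps^t$. By duality, $M$ has cohomology only in degrees
$2,3,4$. Frobenius has finite order on $H^2(\bar M)(1)$ and $H^4(\bar M)(2)$, with
invariants of dimension $\rho=\rk P$. The crystalline groups have the same
dimensions, by purity and \eqref{dec}, so the crystalline $H^2$ is also spanned
by divisors. Hence \eqref{milne} applies for all $\ell$. The groups
$H^i=H^i(M,\Z_\ell(2))$ are finite, except that $H^4$ and $H^5$ have rank $\rho$.

We now identify them. For $i\le1$ the groups $H^i(M,\Z/\ell^n(2))$ vanish, by
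restriction to $\X_U$ if $\ell\neq p$ and by definition if $\ell=p$. So $H^i=0$
for $i\le2$. The flat cohomology groups $\eps^tH^i(\X,\mu_{\ell^n})$ also vanish
for $i\le1$, because $\eps\Pic(\X_U)=\Hom(J_1,J_2)$ is torsion-free. So $P$ is
free. By duality \cite{mi}, $H^i$ is dual to
$\eps^tH^{7-i}(\X,\Q_\ell/\Z_\ell(1))$. Thus $H^i=0$ for $i\ge6$, and the Kummer
sequence gives a surjection $H^5\to P^\vee\otimes\Z_\ell$ whose kernel is dual to
$\Br(M)\{\ell\}$. This kernel is finite, since the ranks agree.

By Proposition~\ref{fg}, for $i=3,4$ the group $H^i_L(M)\otimes\Z_\ell$ embeds in
$H^i$, with torsion-free cokernel $T_\ell H^{i+1}_L(M)$. Numerically trivial
divisors on $\X$ are torsion, so $CH^2(M)\to P^\vee$ has finite cokernel.
Comparing ranks, both embeddings are isomorphisms and the pairing is perfect over
$\Q$. The composite $CH^2(M)\to H^4\to H^5\to P^\vee\otimes\Z_\ell$ is the
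intersection pairing. By \eqref{kahn}, $\chi_\ell$ is therefore the $\ell$-part
of the fraction in the statement. Now \eqref{milne} shows that
$\Br(M)\{\ell\}=0$ for almost all $\ell$, so $\Br(M)$ is finite.

Finally, $\chi(M,\OO)=\chi$ by \eqref{dec}, and by Serre duality the Euler
characteristic of $M$ is $2\chi-2\chi(M,\Omega^1)$. The functional equation gives
$Z^*(M,2)=\pm q^{\chi-\chi(M,\Omega^1)}Z^*(M,1)$, which completes the proof.
\end{proof}

\section{Elements in $K$-theory}

\subsection{The fibre at infinity}

Let $C_i$ be the lattice of $1$-chains on $\Gamma_i$, with the edges orthonormal.
Let $H_i=H_1(\Gamma_i,\Z)$, of rank $g_i$. Its orthogonal complement $B_i$, of
rank $b_i$, is spanned by the stars $v^*=\sum_{o(e)=v}e$ of the vertices.

The reduced fibre $D$ of $\X$ at $\infty$ has a component $D(v_1,v_2)$ for each
pair of vertices and a quadric for each pair of edges. For oriented edges
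$e_1,e_2$, let $E(e_1,e_2)$ be the ruling cut on the quadric by the branch at
their origins. Then $\delta(e_1\otimes e_2)=E(e_1,e_2)-E(e_1,\bar e_2)$ defines a
map on $C_1\otimes C_2$. The cycles $\delta(c)$ are exactly the combinations of
rulings orthogonal to all the quadrics, and
\begin{equation}\label{inter}
D(v_1,v_2)\cdot\delta(c)=-\langle c,v_1^*\otimes v_2^*\rangle .
\end{equation}
Let $\D$ be $CH_2(D)$ modulo pull-backs from the $\Su_i$. It is an extension of
$B_1\otimes B_2$ by the free group on the quadrics, so it is free of rank
$r=b_1b_2+(g_1+b_1)(g_2+b_2)$. Put $\CC=\eps CH_1(D)$, and let $\CC^0$ be the
kernel of $\CC\to\D^\vee$.

\begin{lem}\label{local}
(i) $\CC$ is generated by the rulings, with relations
$\delta(B_1\otimes H_2\oplus H_1\otimes B_2)$. Also
$\eps CH_1(D,1)\cong\D\otimes\F_q^*$.

(ii) The map $\CC\to\D^\vee$ is onto. The map $\CC^0\to(H_1\otimes H_2)^\vee$,
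$\delta(c)\mapsto\langle c,\cdot\rangle$, has finite kernel and cokernel of the
same order.
\end{lem}
\begin{proof}
(i) Map the free group on the double curves of $D$ to the sum of the Picard
groups of the normalized components. The cokernel is $CH_1(D)$, and the kernel is
$CH_1(D,1)/(CH_2(D)\otimes\F_q^*)$. Cancel the four double curves on each quadric
against the exceptional classes of the adjacent branches. The remaining
generators are the rulings, and the classes $a(v_1,v_2)$, $a'(v_1,v_2)$ of
$\PP^1\times\mathrm{pt}$, $\mathrm{pt}\times\PP^1$ on $D(v_1,v_2)$. The remaining
relations are
\[
a(v_1,o(e_2))-a(v_1,t(e_2))=\delta(v_1^*\otimes e_2)
\]
and the symmetric ones for $a'$. The combinations not involving $a,a'$ are
obtained by summing over cycles, and they give the stated relations. Those that
vanish identically are summed over all vertices as well. They are pull-backs from
the $\Su_i$, so $\eps$ kills them. Finally, $\eps$ fixes the rulings and kills
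the curves lying in the sections $s_i$, and these curves together generate
$CH_1(D)$.

(ii) Surjectivity follows from \eqref{inter}, since $B_1\otimes B_2$ is saturated
in the unimodular lattice $C_1\otimes C_2$. The value of $z$ on the second map is
then its value on
\[
(C_1\otimes C_2)/(B_1\otimes H_2\oplus H_1\otimes B_2)\longrightarrow
(B_1\otimes B_2\oplus H_1\otimes H_2)^\vee .
\]
This is the ratio of the covolumes of the two sublattices. It equals $1$, because
$B_i$ and $H_i$ have the same covolume.
\end{proof}

\subsection{Regulators}

For $\xi\in\eps H^3_\M(X_1\times X_2,\Z(2))$, the boundary $\partial\xi$ at
$\infty$ lies in $\CC^0$. We define $\reg(\xi)\in(H_1\otimes H_2)^\vee$ to be its
image. Localization gives an exact sequence
\begin{equation}\label{loc}
0\to\D\otimes\F_q^*\to H^3_\M(M,\Z(2))\to\E\xrightarrow{\partial}\CC\to
CH^2(M)\to\Cl\to0 .
\end{equation}
The first map is injective: use the $\F_q^*$-valued pairing of $H^3_\M$ with
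$1$-cycles, and the surjectivity of $\CC\to\D^\vee$.

Let $\D_A\subset P$ be generated by the components of the finite fibres, and put
$\N=\Hom(J_1,J_2)$. Then $P/\D_A$ is an extension of $\N$ by $\D$. A class in it
that is orthogonal to $\CC$ is numerically trivial on the generic fibre, by
specialization. So it lies in $\D$, and is zero. By Theorem~\ref{global} and
\eqref{loc}, the maps
\begin{equation}\label{two}
\CC/\partial\E\to(P/\D_A)^\vee,\qquad\Cl\to\D_A^\vee
\end{equation}
therefore have finite kernel and cokernel. We define $d_A$ as the order of the
cokernel of the second. With Lemma~\ref{local}, the first gives an exact sequence
\begin{equation}\label{dirichlet}
0\to\E\otimes\Q\xrightarrow{\reg}(H_1\otimes H_2)^\vee\otimes\Q\to
\N^\vee\otimes\Q\to0 .
\end{equation}
As in Dirichlet's unit theorem, $R$ is the absolute determinant of this sequence
with respect to the lattices $\E/\E_\tors$, $(H_1\otimes H_2)^\vee$ and $\N^\vee$.
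If $\N=0$, it is the index of $\reg(\E)$.

The next formula is in substance that of \cite{sr}. We derive it, and the value
in section~7.3, because we need the exact constants, and ours differ from those
printed in \cite{cs,sr}. For $f_i\in H_i$, let $F_i$ be a primitive of $f_i$ on
the universal cover of $\Gamma_i$. We view it as a multivalued harmonic function
on the analytic curve $X_i$.

\begin{lem}\label{trop}
Let $\xi=\sum_j(Z_j,u_j)$, where the $Z_j$ are curves mapping to $X_1\times X_2$
and the divisors of the functions $u_j$ have sum zero there. Then
\[
\reg(\eps\xi)(f_1\otimes f_2)=\pm2\sum_j\int\ord_\infty(u_j)\,F_1'F_2',
\]
the integrals being taken over skeleta of the $Z_j$.
\end{lem}
\begin{proof}
The universal covers of the graphs define a cover of the formal completion of
$\X$ along $D$. On it take the vertical divisor $\mathfrak D$ with multiplicity
$F_1(v_1)F_2(v_2)$ on $D(v_1,v_2)$, and
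$F_1(o(e_1))F_2(o(e_2))+F_1(t(e_1))F_2(t(e_2))$ on the quadrics, for fixed
orientations. A deck transformation adds pull-backs of divisors with harmonic
multiplicities, and these are numerically trivial. So intersection with
$\mathfrak D$ is defined on $CH_1(D)$. It vanishes on curves in the sections
$s_i$, and by \eqref{inter} it sends $\delta(c)$ to
$-\langle c,f_1\otimes f_2\rangle$. The left side is thus
$-\partial\xi\cdot\mathfrak D$.

Local equations of $\mathfrak D$ define a function $F_1F_2+\psi$ on the analytic
cover, where $\psi$ is single valued. After a finite extension of $K_\infty$,
choose regular semistable models of the $Z_j$ that map to $\X$ and on which the
zeros and poles of $u_j$ are rational. Principal divisors have degree zero on
vertical curves, so the contribution of $\psi$ is
$-\sum_j\psi(\operatorname{div}u_j)=0$. The contribution of $F_1F_2$ is the
pairing of $\ord_\infty(u_j)$ with the Laplacian of $F_1F_2$. As the $F_i$ are
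harmonic, this Laplacian is $2F_1'F_2'$.
\end{proof}

\subsection{A special element}

Let $X_1,X_2$ be as in Theorem~\ref{index}, and put $I=I_1I_2$. Fix modular
parametrizations $X_0(I_i)\to X_i$. A generator of $H_i$ pulls back to a harmonic
cochain $f_i$ on the Bruhat--Tits tree $\mathcal T$. This cochain is $c_i$ times
the normalized newform of $X_i$ \cite{gr}, which defines $c_i$.

Let $\Delta_I(z)=\prod_{d\mid I}\Delta(Iz/d)^{\mu(d)}$, where $\Delta$ is the
Drinfeld discriminant. As the cusps are torsion, the pair formed by the diagonal
and $\Delta_I$ can be completed by horizontal and vertical curves to an element
of $H^3_\M(X_0(I)^2,\Q(2))$. For square-free $I$ this is the element
$\Xi_0(I)/\kappa$ of \cite{cs}. Let $\Xi$ be the $\eps$-part of its image on
$X_1\times X_2$.

At a finite $v\nmid I$ the boundary of $\Xi$ vanishes, because $\Delta_I$ is a
unit there and $\eps$ kills horizontal and vertical curves. At $v\mid I$ the
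fibre is the product of an elliptic curve with a union of rational curves, so
$\eps CH_1(\X_v)$ is torsion. Hence $\Xi\in\E\otimes\Q$.

\begin{prop}\label{value}
$\reg(\Xi)(f_1\otimes f_2)=\pm\,c_1c_2\,q^2(q^2-1)\,L_A'(0)/\log q$.
\end{prop}
\begin{proof}
An edge $e$ of $\Gamma_0(I)\backslash\mathcal T$ has length
$n(e)=|\mathrm{Stab}(e)|/(q-1)$ in the skeleton, and $F_i$ has slope
$f_i(e)/n(e)$ on it. For a function $\psi$ on the vertices put
$\mathcal I(\psi)=\sum_e\psi(o(e))f_1(e)f_2(e)/n(e)$, summed over oriented edges.
By Lemma~\ref{trop} the left side is $\pm\mathcal I(\log_q|\Delta_I|)$. Also
$\mathcal I(1)=0$, since the newforms are distinct.

Let $G(z,s)=(q-1)^{-1}\sum_{(c,d)\ne0}|z|_i^s\,|cz+d|^{-2s}$, where $|z|_i$ is
the distance from $z$ to $K_\infty$. Put $y=q^{-2s}$. At the vertex with
$|z|=|z|_i=q^k$, $k\ge0$, counting vectors of each norm gives
\[
G=\frac{q^{ks}}{qy-1}\left(\frac{q^{k+1}y^k(y-1)}{1-q^2y}-1\right).
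\]
There $\log_q|\Delta|=-q^{k+1}+\mathrm{const}$ \cite{ge1}. These vertices
represent all $GL_2(A)$-orbits. So $G(z,0)$ is constant, and
\[
G'(z,0)=-\frac{\log q}{q-1}
\left(\frac{2\log_q|\Delta(z)|}{q^2-1}+\log_q|z|_i\right)+\mathrm{const}.
\]
Put $G_I(z,s)=\sum_{d\mid I}\mu(d)|Id|^{-s}G(Iz/d,s)$. It equals
$\zeta_I(2s)\sum_{\Gamma_\infty\backslash\Gamma_0(I)}|\gamma z|_i^s$, where
$\zeta_I$ is the zeta function of $A[1/I]$. Since $\sum\mu(d)=0$, the derivative
of $\mathcal I(G_I)$ at $s=0$ is
\[
-\frac{2\log q}{(q-1)(q^2-1)}\,\mathcal I(\log_q|\Delta_I|).
\]
We now unfold as in \cite{pa}. Consider the edges joining $|z|_i=q^{-k}$ to
$|z|_i=q^{1-k}$. On them the Fourier coefficients of $f_i$ are
$c_iq^{2-k}a_i(m)$ for $\deg m\le k-2$, where the $a_i(m)$ are the Hecke
eigenvalues. By Parseval, the weighted sum of $f_1f_2$ over these edges modulo
$\Gamma_\infty$ is $c_1c_2q^{3-k}\sum a_1(m)a_2(m)$, over monic $m$ of degree at
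most $k-2$. Multiply by $q^{-ks}+q^{(1-k)s}$ and sum over $k$. As the levels are
coprime, we obtain
\[
\mathcal I(G_I)=c_1c_2\,\frac{(1+q^s)\,q^{1-2s}}{1-q^{-1-s}}\,L_A(s).
\]
Comparing the derivatives at $s=0$ gives the result.
\end{proof}

\section{The final result}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) The finiteness statements follow from Proposition~\ref{fg},
Theorem~\ref{global} and \eqref{loc}. The rank and the kernel of the regulator
are given by \eqref{dirichlet}. By \cite{de}, the complete $L$-function of $V$
has a pole of order $\rk\N$ at $t=q^{-1}$. Its factor at $\infty$ is
$((1-t)(1-qt))^{-g_1g_2}$. Hence $\ord_{s=0}L_A(s)=g_1g_2-\rk\N$.

(b) The number $z(CH^2(M)\to P^\vee)$ is the product of the values of $z$ on the
two maps \eqref{two}. The second value is $|\Cl_\tors|/d_A$. By
Lemma~\ref{local}(ii), the first is
\[
z(\CC^0/\partial\E\to\N^\vee)=R/|(\partial\E)_\tors| .
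\]
By \eqref{loc}, $|H^3_\M(M,\Z(2))|\cdot|(\partial\E)_\tors|=(q-1)^rw$. So
Theorem~\ref{global} becomes
\[
Z^*(M,1)=\pm\,q^\chi(q-1)^{-r}\,hR/w .
\]
Over a field with $Q$ elements, the fibre at $\infty$ contributes
\[
(b_1Q-g_1)(b_2Q-g_2)+(g_1+b_1)(g_2+b_2)(Q^2+2Q)=g_1g_2+(g_1g_2+r)Q+rQ^2
\]
to the point count of $M$. Therefore
\[
Z_A(t)=Z(M,t)\,(1-t)^{g_1g_2}(1-qt)^{g_1g_2+r}(1-q^2t)^r ,
\]
and \eqref{cnf} follows by taking leading coefficients at $t=q^{-1}$.
\end{proof}

\subsection{Application to elliptic curves}

Let $X_1,X_2$ be as in Theorem~\ref{index}. For each irreducible component $C$ of
a finite fibre of $\Su_i$ that does not meet the zero section, let $k_C$ be its
field of constants. The other curve $X_j$ has good reduction at that place. Put
\[
c=\prod\nolimits_C\#X_j(k_C),
\]
the product being over all such $C$ for $i=1,2$. Thus $c=1$ if all finite fibres
are irreducible.

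\begin{proof}[Proof of Theorem~\ref{index}]
Over $A$ the product of the two models is already regular, and every component of
its fibres is a pull-back. So $\D_A=0$, the group $\Cl$ is finite, and $d_A=1$.
The curves are not isogenous, so $\E$ has rank one and
$R=|\reg(\xi)(f_1\otimes f_2)|$. Ordinary double points are rational
singularities, so
\[
\chi=\chi\bigl(\PP^1,\OO(-a_1)\otimes\OO(-a_2)\bigr)=1-a_1-a_2 .
\]
Counting points on the bad fibres gives
\[
Z_A(t)=L_A(s)\prod\nolimits_C
\det\bigl(1-(qt)^{[k_C:\F_q]}\,\mathrm{Frob}_{k_C}\mid H^1(X_j)\bigr).
\]
Hence $Z_A^*=c\,L_A'(0)/\log q$, and Theorem~\ref{main} reads
\[
\frac{L_A'(0)}{\log q}=\pm\,\frac{q-1}{q^{a_1+a_2}}\cdot\frac{hR}{c\,w}.
\]
Substitute this in Proposition~\ref{value}. Since the regulator is injective on
$\E\otimes\Q$, the formula for $\Xi$ follows.
\end{proof}

\end{document}
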